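\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[A Torelli Theorem for Syzygies]
{A Torelli Theorem for the Syzygies of Canonical Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\K}{\mathcal{K}}
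\newcommand{\sL}{\mathcal{L}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Mgb}{\overline{\mathcal{M}}_g}
\newcommand{\Uad}{U_{\mathrm{ad}}}

\begin{document}

\begin{abstract}
All hyperplane sections of a K3 surface have the same syzygies: their
Koszul complexes are quasi-isomorphic as differential graded algebras.
We prove a converse. A general canonical curve of genus $10$ or at
least $12$ is determined by this quasi-isomorphism class. In genus $11$
or at least $13$, the class of a section of a general K3 surface
determines the surface. In both cases the variety is recovered as the
scheme of square-zero derivations of degree one of a graded Lie
superalgebra. We deduce an obstruction for families of curves that
attain the Harris--Morrison slope $6+12/(g+1)$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The slope $s_g$ of $\Mgb$ is the infimum of the numbers $s$ for which
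$s\lambda-\delta$ is effective. Harris and Morrison \cite{HM}
conjectured that
\[
  s_g\ge 6+\frac{12}{g+1}.
\]
The right side is the value of $\delta/\lambda$ on a pencil of
hyperplane sections of a K3 surface, so the conjecture holds when such
pencils cover $\Mgb$, that is, for $g\le9$ and $g=11$. The
counterexamples of Farkas and Popa \cite{FP}, Khosla \cite{Khosla} and
Farkas \cite{FarkasKoszul} are all loci of curves with an unexpected
equation or syzygy. Bakker and Grushevsky \cite{BG} have now shown that
$s_g$ has order $(\log g)^{-2}$. In low genus, divisors defined by
bundles of rank two show that $\Mgb$ is uniruled for $g=16$ \cite{FV}
and of general type for $g=19,20$ \cite{Farkas19}.

There is a simple reason for syzygies to be tied to K3 pencils. Let $A$
be a graded algebra generated by $V=A_1$, and let
\[
  \K(A)=\textstyle\bigwedge^\bullet V\otimes A
\]
be its Koszul complex. This is a commutative differential graded
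algebra, whose homology is the sum of the syzygy spaces $K_{p,q}(A)$.
We say that two algebras, or two embedded varieties, have \emph{the same
syzygies} if their Koszul complexes are joined by a chain of
quasi-isomorphisms of such algebras that respect the internal grading.
This relation remembers the spaces $K_{p,q}$ with their products and
higher products. It forgets $V$, and with it the matrices in the minimal
free resolution. Dividing by a regular linear form does not change the
syzygies. They are therefore constant along a K3 pencil.

It is natural to ask whether anything else is lost. For $g=7,8,9$
everything is lost, since the general curve is a linear section of a
fixed homogeneous space \cite{Mukai}. The Betti numbers, which Voisin
\cite{Voisin} determined for general curves, never see more than a
finite stratification of $\Mg$. We prove the following
(Theorem~\ref{thm:torelli}).
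\begin{quote}
  For $g=10$ and $g\ge12$, no other canonical curve has the same
  syzygies as a general curve of genus $g$. For $g=11$ and $g\ge13$,
  the canonical curves with the same syzygies as a general K3 surface
  of genus $g$ are exactly its hyperplane sections.
\end{quote}
Thus the general curve is determined by its syzygies whenever K3
pencils fail to cover $\Mgb$.

The reconstruction is explicit. The syzygies of a Koszul algebra are
encoded in a graded Lie superalgebra $\n=L_2\oplus L_3\oplus\dotsb$, in
which $L_2$ is dual to the quadrics and $L_3$ is dual to the linear
relations among them. Put
\[
  X(\n)=\{[D]\in\PP(\Der_1\n)\mid D^2=0\},
\]
where $\Der_k\n$ is the space of derivations of degree $k$. Then
$X(\n)$ is the curve in the first case and the surface in the second.
The main difficulty is to exclude derivations that have no geometric
origin. We do this on a union of planes, where the question becomes one
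about a right-angled Coxeter group.

We do not decide the slope conjecture in any new genus, and we do not
determine the Kodaira dimension of $\Mgb$ for $g=17$ or $18$. What we
obtain for slopes is Proposition~\ref{prop:slope}, which has a
semistability hypothesis that we could not remove.

The Lie superalgebra of syzygies is due to Movshev and Schwarz and to
Gorodentsev, Khoroshkin and Rudakov \cite{GKR}. It is a truncation of
the homotopy Lie algebra \cite{Avramov}. Rings up to regular sequences
were studied by Herzog \cite{Herzog} and Buchweitz. The closest results
on curves are Wahl's obstruction to extensions \cite{Wahl}, its converse
by Arbarello, Bruno and Sernesi \cite{ABS}, and the universal extension
of Ciliberto, Dedieu and Sernesi \cite{CDS}. These results, like Mukai's
reconstruction of a K3 surface \cite{Feyz}, start from the curve itself.
Polishchuk \cite{PolAinf} recovers a pointed curve from a different
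$A_\infty$-algebra, formed from a generator of its derived category. In
topology, a flag triangulation of the $2$-sphere without induced
$4$-cycles is determined by its Tor algebra \cite{FMW}, and our
degeneration satisfies a similar condition. The derivations of
Yang--Mills algebras were computed in \cite{HS}. Our computation instead
adapts the Mayer--Vietoris method for amalgamated products of groups.

Section~\ref{sec:recon} derives the reconstruction statements from our
main result, Theorem~\ref{main-thm}. That theorem is stated in
Section~\ref{sec:lie}, after the necessary definitions.
Section~\ref{sec:special} describes the degeneration and reduces the
theorem to a list of lemmas, which are proved in
Section~\ref{sec:proofs}.

\begin{notation}
We work over $\C$, and $g\ge10$ from now on. We write $\PP(W)$ for the
space of lines in $W$. Lie superalgebras are positively graded, and
parity is degree modulo $2$. A K3 surface of genus $g$ is embedded in
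$\PP^g$ by a primitive polarization of degree $2g-2$. We write
$\mathcal H_g$ for the irreducible component of the Hilbert scheme that
contains these surfaces.
\end{notation}

\section{Reconstructing a Curve from Its Syzygies}
\label{sec:recon}

For a canonical curve $C$, let $r(C)$ be the corank of the Wahl map
\[
  \textstyle\bigwedge^2H^0(K_C)\to H^0(K_C^{\otimes3}).
\]
Theorem~\ref{main-thm} concerns an open condition on $\n$, which we call
\emph{tautness}. It says that general curves and general K3 surfaces
are taut. It also says that if $C$ is taut, then $X(\n)$ lies in
$\PP^{g-1+r(C)}$, and every variety with the same syzygies as $C$ is a
cone over a linear section of $X(\n)$. Here and below, the vertex of a
cone may be empty.

\begin{thm}\label{thm:torelli}
\begin{enumerate}
\item Let $C$ be a general canonical curve of genus $g=10$ or $g\ge12$.
  Then $X(\n(C))\cong C$, and every canonical curve with the same
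  syzygies as $C$ is isomorphic to $C$.
\item Let $S$ be a general K3 surface of genus $g=11$ or $g\ge13$, and
  let $C$ be any hyperplane section of $S$. Then $X(\n(C))\cong S$, and
  every canonical curve with the same syzygies as $C$ is isomorphic to
  a hyperplane section of $S$.
\end{enumerate}
\end{thm}

\begin{proof}
In the first case $r(C)=0$, by Ciliberto, Harris and Miranda
\cite{CHM}. Theorem~\ref{main-thm} then presents $C\subset\PP^{g-1}$ as
a linear section of $X(\n)\subset\PP^{g-1}$, so the two are equal. A
second canonical curve with the same syzygies has the same number of
quadrics, hence the same genus. It is not a cone, so it too equals
$X(\n)$.

In the second case $\n(C)=\n(S)$ for every hyperplane section. A
general section has $r=1$, by Ciliberto, Lopez and Miranda \cite{CLM}.
Hence $X(\n)\subset\PP^g$. The surface $S\subset\PP^g$ is a linear
section of $X(\n)$, so $S=X(\n)$. The last assertion follows as before.
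\end{proof}

The quotient of a canonical ring by two sections without common zeros
is an Artinian Gorenstein algebra with socle in degree $3$. It
corresponds to a cubic form in $g-2$ variables, called an \emph{apolar
cubic} of the curve \cite{IR}.

\begin{cor}
Let $C$ be a general canonical curve of genus $10$ or at least $12$,
and let $C'$ be any canonical curve. If some hyperplane section, or some
apolar cubic, of $C'$ is projectively equivalent to one of $C$, then
$C'\cong C$.
\end{cor}

\begin{proof}
The two canonical rings have isomorphic quotients by regular sequences
of linear forms, so they have the same syzygies.
\end{proof}

In a family of curves with Koszul canonical rings, the spaces $L_i$
form vector bundles $\sL_i$ on the base. On a Lefschetz pencil in a
general K3 surface $S$ we have
\begin{equation}\label{eq:pencil}
  \deg\lambda=g+1,\qquad \deg\delta=6g+18,\qquad
  \sL_i=L_i(S)\otimes\mathcal O_{\PP^1}(-i)\quad(i\ge2).
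\end{equation}
The last formula holds because the relative dualizing sheaf is
$\mathcal O_S(1)\boxtimes\mathcal O_{\PP^1}(1)$. In particular these
bundles are semistable. The next result shows that, for $g\ne11$, no
family through the general curve behaves in the same way.

\begin{prop}\label{prop:slope}
Let $f\colon\mathcal C\to B$ be a non-isotrivial family of irreducible
stable curves over a smooth projective curve. Suppose that every fiber
has a Koszul canonical ring whose ideal has only linear first syzygies,
and that the general fiber $C$ is smooth and taut. If
\[
  \frac{\deg\delta}{\deg\lambda}=6+\frac{12}{g+1}
\]
and $\sL_2,\dotsc,\sL_{g+2}$ are semistable, then $r(C)>0$.
\end{prop}

\begin{proof}
The resolution (K2) of Section~\ref{sec:lie} expresses the class of
$\sL_i$ in terms of Schur functors of the bundles
$f_*\omega_f^{\otimes j}$. Thus $\deg\sL_i$ is a linear form in
$\deg\lambda$ and $\deg\delta$ that depends only on $g$ and $i$. Put
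$h=\deg\lambda/(g+1)>0$. Comparison with \eqref{eq:pencil} shows that
$\sL_i$ has slope $-ih$ for $i\ge2$.

By \eqref{eq:der} below, the derivations of degree one form the kernel
$\mathcal D$ of a map between two bundles. Tensor products of semistable
bundles are semistable, so both bundles are semistable of slope $-h$.
Hence $\mathcal D$ has slope $-h$.

The bracket maps $\sL_1=(f_*\omega_f)^\vee$ to $\mathcal D$. For
$0\ne y\in L_1$, the map $\ad y\colon L_2\to L_3$ is the transpose of
the presentation matrix of the canonical ideal, evaluated at $y$. This
matrix is non-zero, since the ideal sheaf has at most $g-2<\dim L_2$
local generators. So $\sL_1$ is a subbundle of $\mathcal D$. If
$r(C)=0$, then $\mathcal D$ has rank $g$ by Theorem~\ref{main-thm}, and
$\mathcal D=\sL_1$. But $\sL_1$ has slope $-(g+1)h/g$, a contradiction.
\end{proof}

\section{The Lie Superalgebra of Syzygies}
\label{sec:lie}

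\begin{defn}
Let $A=\Sym V/I$ be a Koszul algebra. Let $L=L(A)$ be the Lie
superalgebra generated by $L_1=V^\vee$, with relations
$I_2^\perp\subset\Sym^2V^\vee$. Set
\[
  \n=\n(A)=\bigoplus_{i\ge2}L_i .
\]
Then $L_2=I_2^\vee$, and $\Proj A\subset\PP(L_1)$ has equations
$[y,y]=0$. The enveloping algebra $U$ of $L$ is the Koszul dual of $A$.
\end{defn}

We use the following standard facts; see \cite[Chapters 1--2]{PP},
\cite[Sections 7 and 10]{Avramov} and \cite{GKR}.
\begin{itemize}
\item[(K1)] For a graded $U$-module $M$, the groups
  $H^q(L,M)=\Ext^q_U(\C,M)$ are computed by the complex
  $A_\bullet\otimes M$. Its differential is $\sum x_v\otimes\xi_v$,
  where $x_v$ and $\xi_v$ are dual bases of $V$ and $L_1$. For $M=U$,
  the same complex, graded by the degree in $U$, computes
  $\Ext_A(\C,A)$.
\item[(K2)] The Chevalley--Eilenberg algebra $C^*(L)$ is a resolution
  of $A$, and is its minimal model over $\Sym V$. The generators
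  $L_i^\vee$ have internal degree $i$ and homological degree $i-1$.
\item[(K3)] A standard graded algebra is Koszul if and only if, for
  every $j$, the generators of homological degree $j$ of its minimal
  model have internal degree $j+1$.
\end{itemize}

Reducing the minimal model of a standard graded algebra modulo $V$
gives the minimal model of its Koszul complex. If $A$ is Koszul, this
reduction is $C^*(\n)$, so that
\begin{equation}\label{eq:betti}
  H^q(\n,\C)_{p+q}=K_{p,q}(A).
\end{equation}
Minimal models are unique up to isomorphism. By (K3), an algebra $A'$
with the same syzygies as $A$ is therefore Koszul. An isomorphism
$C^*(\n(A))\to C^*(\n(A'))$ is linear on generators, because internal
degree minus homological degree counts the factors in a monomial. So
$A$ and $A'$ have the same syzygies if and only if
$\n(A)\cong\n(A')$.

By (K2), the module $I/I^2$ is the cokernel of
$A\otimes L_3^\vee\to A\otimes L_2^\vee$. Comparing with the
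$1$-cocycles in (K1), we obtain
\begin{equation}\label{eq:normal}
  \Der_1L=\ker(A_1\otimes L_2\to A_2\otimes L_3)=\Hom_A(I/I^2,A)_{-1}.
\end{equation}

\begin{defn}
An \emph{algebra of genus $g$} is a Gorenstein Koszul algebra with
$h$-vector $(1,g-2,g-2,1)$. It is \emph{taut} if
\begin{itemize}
\item the center of $\n$ is zero in degrees $2$ and $3$, and
\item every derivation of $\n$ of degree $2$ is inner.
\end{itemize}
We apply the same word to the projective scheme that it defines. The
scheme $X(\n)\subset\PP(\Der_1\n)$ is defined by the quadratic equations
$[D,D]=0$.
\end{defn}

The canonical ring of a smooth curve that is neither hyperelliptic nor
trigonal is an algebra of genus $g$ \cite{PolKoszul}. So is the ring of
a K3 surface with such a hyperplane section.

The Koszul complex of an Artinian reduction of an algebra of genus $g$
vanishes in internal degrees greater than $g+1$. By \eqref{eq:betti},
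the generators and relations of $\n$ have degree at most $g+1$. Hence
\begin{equation}\label{eq:der}
  \Der_k\n=\ker\Bigl(\bigoplus_{i\le g+1}\Hom(L_i,L_{i+k})\to
  \bigoplus_{i+j\le g+1}\Hom(L_i\otimes L_j,L_{i+j+k})\Bigr),
\end{equation}
where $i,j\ge2$ and the map measures the failure of the Leibniz rule.

\begin{rmk}\label{rmk:open}
Tautness is an open condition in a flat family of algebras of genus $g$
over a reduced base. Indeed, $\dim L_i$ is determined by the Hilbert
series, so the $L_i$ form vector bundles. Both $\Der_2\n$ and the graded
pieces of the center are kernels of maps of vector bundles, so their
dimensions are upper semicontinuous. Finally, $L_2$ embeds in $\Der_2\n$
wherever the center vanishes in degree $2$.
\end{rmk}

We can now state the main result.

\begin{thm}\label{main-thm}
Let $g\ge10$.
\begin{enumerate}
\item A general K3 surface of genus $g$ is taut, and so is a general
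  canonical curve of genus $g$.
\item Let $C$ be a smooth taut canonical curve, and put $\n=\n(C)$ and
  $r=r(C)$. Then $\dim\Der_1\n=g+r$, and $X(\n)\subset\PP^{g-1+r}$ is
  arithmetically Gorenstein of dimension $1+r$.
\item If a standard graded algebra $A'$ has the same syzygies as such a
  curve $C$, then $\Proj A'$ is a cone over a linear section of
  $X(\n)$.
\end{enumerate}
\end{thm}

\section{A Special Union of Planes}
\label{sec:special}

The substance of Theorem~\ref{main-thm} is its first part. By
Remark~\ref{rmk:open}, it is enough to find one taut limit of K3
surfaces. We define such a limit in Section~\ref{sec:def}, and we
compute its derivations in Section~\ref{sec:comp}.

\subsection{Definition of the Surface}
\label{sec:def}

\begin{defn}
Put $n=g+1\ge11$, and label the vertices of an $n$-gon cyclically by
$\Z/n$. For $e\in\{0,4\}$, let $P_e$ be the zigzag triangulation whose
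triangles are the triples
\[
  \{i,\ i+1,\ e-i\}
\]
with three distinct entries. Let $\Delta$ be obtained by gluing $P_0$
and $P_4$ along the $n$-gon.
\end{defn}

The edges of $P_e$ are the sides of the $n$-gon and the pairs of
distinct vertices with sum $e$ or $e+1$. The two triangulations have no
diagonal in common, so $\Delta$ is a simplicial $2$-sphere. We write
$\lk v$ for the set of neighbors of a vertex $v$, and
$\st v=\lk v\cup\{v\}$. A \emph{square} is an induced $4$-cycle. The
empty set counts as a simplex.

\begin{lemma}\label{lem:sphere}
The complex $\Delta$ is flag: pairwise adjacent vertices form a simplex.
Every square is the link of a vertex $c$ of valence $4$, and two
opposite vertices of that square have no common neighbor outside
$\st c$.
\end{lemma}

Let $\C[\Delta]$ be the Stanley--Reisner ring. It is Koszul because
$\Delta$ is flag \cite{Froberg}, and Gorenstein of dimension $3$ because
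$\Delta$ is a sphere \cite[Chapter II]{Stanley}. Thus it is an algebra
of genus $g$.

\begin{lemma}\label{lem:smooth}
The union of planes $\Proj\C[\Delta]\subset\PP^g$ belongs to
$\mathcal H_g$.
\end{lemma}

\subsection{Computations on the Special Surface}
\label{sec:comp}

In this subsection $A=\C[\Delta]$. The algebra $U$ has one generator
$\xi_v$ for each vertex, with relations
\[
  \xi_v^2=0,\qquad
  \xi_v\xi_w+\xi_w\xi_v=0\quad\text{for adjacent $v$ and $w$.}
\]
We grade everything by $\Z^n$, giving $\xi_v$ the degree $e_v$ and
$x_v$ the degree $-e_v$. Modules are assumed graded in this sense, and
we abbreviate $H^q(L,M)$ to $H^q(M)$. For a set $\Gamma$ of vertices,
let $U_\Gamma$ be the subalgebra generated by the $\xi_v$ with
$v\in\Gamma$, and put
\[
  \Ind_\Gamma N=U\otimes_{U_\Gamma}N .
\]
We write $\Uad$ for $U$ with the adjoint action.

\begin{lemma}\label{lem:MV}
For $v\in\Gamma$ and any $U_\Gamma$-module $N$, there is an exact
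sequence
\[
  0\to\Ind_{\Gamma\cap\lk v}N\to
  \Ind_{\Gamma\setminus\{v\}}N\oplus\Ind_{\Gamma\cap\st v}N\to
  \Ind_\Gamma N\to0 .
\]
\end{lemma}

\begin{lemma}\label{lem:induced}
Let $N$ be a $U_\Gamma$-module.
\begin{enumerate}
\item If $\Gamma$ is a simplex, then $H^q(\Ind_\Gamma N)=0$ for $q\le2$.
\item Suppose that $u\notin\Gamma$ and that every multidegree of $N$ has
  $u$-coordinate zero. Then $H^q(\Ind_\Gamma N)_\alpha=0$ for all $q$
  whenever $\alpha_u\ne0$.
\end{enumerate}
\end{lemma}

Call a set of vertices \emph{small} if it is a simplex or is contained
in the star of a vertex of valence $4$.

\begin{lemma}\label{lem:adjoint}
If $\supp\alpha$ is not small, then
$H^0(\Uad)_\alpha=H^1(\Uad)_\alpha=0$.
\end{lemma}

\begin{lemma}\label{lem:derivations}
The center of $L$ is zero, and every derivation of $L$ of degree at
least $2$ is inner.
\end{lemma}

\begin{lemma}\label{lem:taut}
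The algebra $\C[\Delta]$ is taut.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main-thm}]
(1) By Lemma~\ref{lem:smooth}, there is a curve in $\mathcal H_g$
through $\Proj\C[\Delta]$ whose general member is a smooth K3 surface
with a section that is neither hyperelliptic nor trigonal. The special
member is arithmetically Cohen--Macaulay. After shrinking the curve, the
coordinate rings therefore form a flat family of algebras of genus $g$.
By Lemma~\ref{lem:taut} and Remark~\ref{rmk:open}, some smooth K3
surface is taut, and hence so is the general one. Its smooth hyperplane
sections have the same $\n$, so they are taut. Remark~\ref{rmk:open} and
the irreducibility of $\Mg$ give the statement for curves.

(3) By tautness, $\Der_2\n=L_2$. We may thus define a bracket on
\[
  \widehat L=\Der_1\n\oplus\n,
\]
using the commutator of derivations, their action on $\n$, and the
bracket of $\n$. The Jacobi identity holds by construction when one of
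its arguments lies in $\n$. For three elements of $\Der_1\n$, the Jacobi
expression is an element of $L_3$ that acts trivially on $\n$, so it is
zero. Hence $\widehat L$ is a Lie superalgebra.

The algebra $A'$ is Koszul, and we may identify $\n(A')$ with $\n$. The
adjoint action extends this identification to a homomorphism
$L(A')\to\widehat L$. In particular the linear map
\[
  L_1(A')\to\Der_1\n
\]
pulls back the equations $[D,D]=0$ to the equations $[y,y]=0$ of
$\Proj A'$. So $\Proj A'$ is a cone, with vertex the kernel of this map,
over the section of $X(\n)$ by its image.

(2) The curve $C$ is not a cone, so $L=L(C)$ embeds in $\widehat L$. It
is an ideal, because it contains $\n$. Every element of $\Der_1\n$
therefore extends to a derivation of $L$. The extension is unique: a
derivation of degree one that kills $\n$ maps $L_1$ into the degree $2$
part of the center of $\n$. By \eqref{eq:normal}, and since the
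canonical ring has depth $2$,
\[
  \Der_1\n=\Der_1L=H^0(N_{C/\PP^{g-1}}(-1)).
\]
This space has dimension $g+r$ \cite{Wahl}.

The complex $C^*(\widehat L)$ is free over the polynomial ring $R$ on
the $r$-dimensional space $(\Der_1\n/L_1)^\vee$. Its fiber at the origin
is $C^*(L)$, which has homology only in degree zero. By the graded
Nakayama lemma, the same holds for $C^*(\widehat L)$, and its zeroth
homology is free over $R$. That homology is the ring defined by the
quadrics $[D,D]$. Its quotient by a regular sequence of $r$ linear forms
is thus the canonical ring of $C$. So it is Gorenstein of dimension
$2+r$.
\end{proof}

\section{Proofs of Lemmas}
\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:sphere}]
Call a diagonal of $P_e$ an $e$-chord. In a triangulated polygon, every
$3$-cycle is a triangle and every $4$-cycle has a diagonal. So we need
only study $3$-cycles and squares that contain chords of both types.

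If two $e$-chords share a vertex, their other ends are joined by a side
of the $n$-gon. Hence two chords of the same type are never consecutive
in the cycles under study. Following a $0$-chord and then a $4$-chord
increases the label by $3$, $4$ or $5$. A path made of one chord of each
type and at most two sides, in any order, therefore changes the label by
an integer of absolute value between $1$ and $7$. A path of four
alternating chords changes it by an integer of absolute value between
$6$ and $10$. Since $n\ge11$, none of these paths is closed.

It follows that every $3$-cycle is a triangle. Since $\Delta$ is not the
boundary of a tetrahedron, it is flag.

It also follows that a square consists of a side $\{i,i+1\}$, two
$e$-chords $\{i,j\}$ and $\{i+1,k\}$, and an $e'$-chord $\{j,k\}$, where
$\{e,e'\}=\{0,4\}$. Put $c=e-i$. Then $j\in\{c,c+1\}$ and
$k\in\{c-1,c\}$. If $j$ or $k$ were equal to $c$, the square would have
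a diagonal. So $j=c+1$ and $k=c-1$, and $2c\in\{e',e'+1\}$. The
neighbors of $c$ are then $c\pm1$, $i$ and $i+1$, so the square is
$\lk c$.

Call a vertex $c$ an \emph{ear} if $2c\in\{0,1,4,5\}$. We have shown
that every square is the link of an ear. For a neighbor $w$ of an ear
$c$ we have
\begin{align*}
  2w&\in\{-2,-1,2,3,7,8,9,10\} &&\text{if } 2c\in\{0,1\},\\
  2w&\in\{-5,-4,-3,-2,2,3,6,7\} &&\text{if } 2c\in\{4,5\}.
\end{align*}
Since $n\ge11$, no two ears are adjacent. Suppose that opposite vertices
$a,b$ of the square $\lk c$ had a common neighbor $w\notin\st c$. Then
$a,c,b,w$ would be a square, and hence the link of an ear adjacent to
$c$. This is impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
The lines spanned by the divisors of a pencil of degree $2$ on an
elliptic normal curve in $\PP^g$ sweep out a rational normal scroll.
Ciliberto, Lopez and Miranda \cite{CLM} show that a general union of two
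such scrolls, for the same elliptic curve, belongs to $\mathcal H_g$. As
they do, we degenerate the scrolls to unions of planes.

For $0<|q|<1$, embed $\C^*/q^{2n\Z}$ in $\PP^{n-1}$ by the functions
\[
  \theta_j(z)=\sum_{m\equiv j\bmod n}q^{m^2}z^m,\qquad j\in\Z/n .
\]
Let $p_j$ be the coordinate vectors. Fix $w\in\C^*$ and let $q\to0$. The
point $z=wq^{-2i-1}$ tends to $[p_i+wp_{i+1}]$, and the point
$z=wq^{-2j}$ tends to $[p_j]$.

Choose general constants $t_0$ and $t_4$, and take the pencils defined
by the involutions $z\mapsto t_eq^{-2e-1}/z$. The partner of
$wq^{-2i-1}$ tends to $[p_{e-i}]$. As $w$ varies, the limits of the
corresponding lines fill a dense subset of the plane spanned by $p_i$,
$p_{i+1}$ and $p_{e-i}$. Any limit in $\mathcal H_g$ of the union of the
two scrolls therefore contains the reduced scheme $\Proj\C[\Delta]$.
Both schemes have Hilbert polynomial $(g-1)m^2+2$, so they are equal.
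\end{proof}

For the remaining proofs, let $W$ be the right-angled Coxeter group with
one involution for each vertex, in which adjacent vertices commute. The
algebra $U$ has a basis of monomials $\xi_w$, indexed by $w\in W$ and
well defined up to sign. The product $\xi_w\xi_{w'}$ is $\pm\xi_{ww'}$
if the lengths add, and is zero otherwise. In particular $U$ is free
over each $U_\Gamma$, so $\Ind_\Gamma$ is exact. The letters in which a
reduced word for $w$ can end commute with one another. They form a
simplex, which we denote by $R(w)$.

\begin{proof}[Proof of Lemma \ref{lem:MV}]
It suffices to prove exactness with $U_\Gamma$ in place of $U$. The Hopf
algebra structure gives natural isomorphisms
\[
  U_\Gamma\otimes_{U_{\Gamma'}}N\cong
  (U_\Gamma\otimes_{U_{\Gamma'}}\C)\otimes N
  \qquad(\Gamma'\subset\Gamma),
\]
so we may also assume that $N=\C$. The space
$U_\Gamma\otimes_{U_{\Gamma'}}\C$ has a basis indexed by the
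$w\in W_\Gamma$ for which $R(w)$ avoids $\Gamma'$, and the sequence
splits according to $w$.

For $w=1$ we obtain $0\to\C\to\C^2\to\C\to0$. Let $w\ne1$. If $R(w)$
meets $\lk v$, then all terms vanish. Otherwise the simplex $R(w)$
either equals $\{v\}$ or avoids $\st v$. In both cases $w$ occurs in the
first term and in exactly one summand of the second, and nowhere else.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:induced}]
Since $\Delta$ is a $2$-sphere, $\Ext_A(\C,A)$ is one-dimensional, and
lies in cohomological degree $3$ and multidegree $0$
\cite[Chapter II]{Stanley}. In the complex $A\otimes U$ of (K1), it is
thus represented in $A_3\otimes U_3$. Hence
\begin{equation}\label{eq:free}
  H^q(U)=0\text{ for }q\ne3,\qquad H^3(U)=\C\text{ in multidegree }0,
\end{equation}
where $U$ is the left regular module.

Suppose first that $\Gamma$ is a simplex. Then $U_\Gamma$ is an exterior
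algebra, and $N$ embeds in the free module $\Hom_\C(U_\Gamma,N)$.
Repeating this gives an exact sequence
\[
  0\to N\to F^0\to F^1\to\dotsb
\]
with each $F^i$ free. By \eqref{eq:free}, the group $H^q(\Ind_\Gamma N)$
is the cohomology in degree $q-3$ of the complex
$H^3(\Ind_\Gamma F^\bullet)$. This proves (1). It also proves (2) for a
simplex, since the multidegrees of the $F^i$ then have $u$-coordinate
zero.

If $\Gamma$ is not a simplex, it contains a vertex $v$ that is not
adjacent to some other vertex of $\Gamma$. The three subsets in
Lemma~\ref{lem:MV} are then smaller than $\Gamma$, and (2) follows by
induction.
\end{proof}

We next decompose $\Uad$ as a $U_\Gamma$-module. Let $d$ be the shortest
element of a double coset $W_\Gamma dW_\Gamma$, and let $\Gamma_d$ be
the set of vertices of $\Gamma$ adjacent to every letter of $d$. Then
$W_\Gamma\cap dW_\Gamma d^{-1}=W_{\Gamma_d}$. Each element of the double
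coset is uniquely a product $w_1dw_2$ with $w_1,w_2\in W_\Gamma$ and
$w_1$ shortest in $w_1W_{\Gamma_d}$, and the lengths add
\cite[Section 2.3]{AB}.

The span of the double coset is a $U_\Gamma$-submodule of $\Uad$. For
$m\in\xi_dU_\Gamma$, the element $\ad(\xi_{w_1})m$ equals $\xi_{w_1}m$
up to terms with shorter first factor. It follows that
\begin{equation}\label{eq:cosets}
  \Uad\cong\bigoplus_d\,U_\Gamma\otimes_{U_{\Gamma_d}}\xi_dU_\Gamma ,
\end{equation}
where $U_{\Gamma_d}$ acts on $\xi_dU_\Gamma$ by the adjoint action. The
set $dW_\Gamma$ is a union of double cosets of $W_{\Gamma_d}$. So
$\xi_dU_\Gamma$ is a direct summand of $\Uad$ as a
$U_{\Gamma_d}$-module.

\begin{proof}[Proof of Lemma \ref{lem:adjoint}]
Choose distinct non-adjacent vertices $u,v\in\supp\alpha$. Call a
$U$-module $M$ \emph{negligible} if $H^q(M)_\alpha=0$ for $q\le2$. This
property passes to direct sums and to direct summands. Call $\Gamma$
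\emph{good} if $\Ind_\Gamma\Uad$ is negligible. By \eqref{eq:cosets},
$\Ind_\Gamma\Uad$ is a direct sum of terms indexed by $d$, and the term
of index $d$ is a direct summand of $\Ind_{\Gamma_d}\Uad$.

We show by induction on its size that every $\Gamma\subset\lk v$ is
good. Simplices are good by Lemma~\ref{lem:induced}(1), so suppose that
$\Gamma$ contains distinct non-adjacent vertices $a$ and $b$. The terms
with $\Gamma_d\ne\Gamma$ are negligible by induction. The other terms
add up to $\Ind_\Gamma U_{\Gamma\cup\Gamma^\perp}$, where $\Gamma^\perp$
is the set of vertices adjacent to all of $\Gamma$. By
Lemma~\ref{lem:induced}(2), this module is negligible unless
\[
  \supp\alpha\subset\Gamma\cup\Gamma^\perp .
\]
Suppose that this inclusion holds. Neither $u$ nor $v$ lies in $\lk v$,
so both lie in $\Gamma^\perp$. Then $a,u,b,v$ is a square, say $\lk c$.
By Lemma~\ref{lem:sphere},
\[
  \Gamma\subset\lk u\cap\lk v\subset\st c,\qquad
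  \Gamma^\perp\subset\lk a\cap\lk b\subset\st c .
\]
So $\supp\alpha$ is small, contrary to hypothesis. This completes the
induction.

Now let $\Gamma$ be either $\st v$ or the complement of $\{v\}$. Any
index $d\ne1$ has a letter outside $\Gamma$, and in both cases this
forces $\Gamma_d\subset\lk v$. These terms are therefore negligible. The
term of index $1$ is $\Ind_\Gamma U_\Gamma$, with the adjoint action on
$U_\Gamma$. It is negligible by Lemma~\ref{lem:induced}(2), applied to
the vertex $u$ in the first case and to $v$ in the second.

Finally, apply Lemma~\ref{lem:MV} to the set of all vertices, with
$N=\Uad$. It presents $\Uad$ as the quotient of a negligible module by a
negligible submodule. The long exact sequence gives the result.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:derivations}]
By the Poincar\'e--Birkhoff--Witt theorem, $L$ is a direct summand of
$\Uad$. Its center is $H^0(L)$, and its derivations modulo inner ones
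form $H^1(L)$. By Lemma~\ref{lem:adjoint}, we need only consider
multidegrees $\alpha$ with small support.

Since $[\xi_a,[\xi_a,\xi_b]]=0$, the homogeneous elements of $L$ with
small support are the multiples of the generators $\xi_v$ and of the
elements
\[
  z=[\xi_a,\xi_b]=\xi_a\xi_b+\xi_b\xi_a ,
\]
where $a,b$ are opposite vertices of a square $\lk c$. No generator is
central, since no vertex of a flag sphere is adjacent to all the others.
The element $z$ commutes with $\xi_w$ for $w\in\st c$. If
$w\notin\st c$, then $w$ is not adjacent to both $a$ and $b$. The
monomial $\xi_a\xi_b\xi_w$ then cannot be rewritten to begin with
$\xi_w$, so $[z,\xi_w]\ne0$. Thus the center is zero. In the same way,
the monomial $\xi_a\xi_b\xi_w\xi_{w'}$ shows that
\begin{equation}\label{eq:nonzero}
  [[z,\xi_w],\xi_{w'}]\ne0
  \quad\text{for adjacent }w,w'\notin\st c .
\end{equation}

Let $D$ be a derivation of multidegree $\alpha$, with small support and
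total degree at least $2$. Suppose that $\alpha_v<0$ for some $v$. Then
$D\xi_w=0$ for $w\ne v$. Moreover $D\xi_v$ has small support and degree
at least $3$, so it is zero as well. We may therefore assume that
$\alpha\ge0$.

We claim that $D\xi_w\in[L_\alpha,\xi_w]$ for every vertex $w$. If
$\supp\alpha\subset\st w$, then $L_{\alpha+e_w}=0$ and there is nothing
to prove. Otherwise apply \eqref{eq:cosets} with $\Gamma=\{w\}$. It
writes $\Uad$ as the sum of $U_{\st w}$ and a free $U_{\{w\}}$-module.
So the square-zero operator $\ad\xi_w$ is exact in multidegree
$\alpha+e_w$, on $\Uad$ and hence on $L$. The relation $[\xi_w,\xi_w]=0$
gives $[\xi_w,D\xi_w]=0$, and the claim follows.

Thus $D=0$ unless $L_\alpha$ is spanned by one of the elements $z$
above. In that case
\[
  D\xi_w=t_w[z,\xi_w]
\]
for some scalars $t_w$, and both sides vanish for $w\in\st c$. Let
$w,w'\notin\st c$ be adjacent. Applying $D$ to $[\xi_w,\xi_{w'}]=0$ and
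using \eqref{eq:nonzero}, we find that $t_w=t_{w'}$. The star of $c$ is
a full subcomplex and a closed disc. Its complement in the sphere is
connected, and retracts onto the full subcomplex on the remaining
vertices. Hence $t_w$ has a constant value $t$ outside $\st c$, and
$D=t\ad z$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:taut}]
The enveloping algebra of $L/\n$ is the exterior algebra on $L_1$. Every
non-zero graded module over it has a non-zero homogeneous element that
is killed by $L_1$.

Apply this first to the centralizer of $\n$ in $L$. Such an element
would be central in $L$, so the centralizer is zero by
Lemma~\ref{lem:derivations}. In particular $\n$ has zero center, and we
may regard $L$ as a subalgebra of $\Der\n$.

Apply it next to $\bigoplus_{k\ge2}\Der_k\n/L_k$, on which $\n$ acts
trivially because $[D,\ad m]=\ad(Dm)$. Suppose that this module is
non-zero. Then there is a homogeneous derivation $D\notin L$ of degree
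at least $2$ with $[D,L_1]\subset L$. The operator $[D,\,\cdot\,]$ is a
derivation of $L$. By Lemma~\ref{lem:derivations}, it equals $\ad a$ for
some $a\in L$. Restricting to $\n$, we find that $Dm=[a,m]$ for all
$m\in\n$. So $D\in L$, a contradiction. In particular $\Der_2\n=L_2$.
\end{proof}

\end{document}
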